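\documentclass[11pt,a4paper]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label={\rm(\alph*)},itemsep=1pt}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\bd}{\mathbf d}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sym}{Sym}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{The number of finite groups with given prime divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a finite set of primes. For all $N$ composed of these primes we determine
the number of groups of order $N$ up to a factor polynomial in $N$. We prove
that nilpotency of a random group of order $N$ has a sharp threshold, and we
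obtain asymptotic formulae on both sides of it.
\end{abstract}

\section{Introduction}

Two basic questions about an integer $N$ are how many groups of order $N$ there
are and what a typical one looks like. We count groups up to isomorphism and
write $f(N)$ for their number. The book \cite{BNV} gives an account of the
subject and its history.

Both questions have recently been answered for prime powers. Higman \cite{Hig}
and Sims \cite{Sims} found the leading term of $\log f(p^n)$. Su and Xia
\cite{SX} and Li and Qiao \cite{LQ} found the second term and proved that
almost all groups of order $p^n$ have class two, and \cite{SX} contains an
asymptotic formula for $f(p^n)$. Both papers also show that almost all groups
of order at most $x$ are $2$-groups. That statement does not describe the
groups of any individual order with two or more prime divisors.

For $N=\prod p^{e_p}$ with largest exponent $\mu$, the general estimate is due
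to Pyber \cite{Pyb}:
\[ \prod_p f(p^{e_p})\;\le\; f(N)\;\le\; N^{O(\mu)}\prod_p f(p^{e_p}). \]
The left side counts the nilpotent groups, and the gap leaves open whether
they are typical or rare. Exact formulae exist for small exponents, for
example for cubefree $N$ \cite{DJ}. For larger exponents there is computational
evidence, see \cite{BE,EH}. In particular, Eick and Horn \cite{EH} constructed
the $15\,756\,130$ groups of order $2^8\cdot3^2$. Fewer than one percent of
these are nilpotent, and more than half descend from one group of order $288$.

The aim of this paper is to treat all orders with a fixed set of prime
divisors, without any restriction on the exponents and without assuming
solvability. We prove that
\[ \log f(N)=\sum_{q\mid N}\max\Bigl\{\bigl(\tfrac2{27}e_q^3-\tfrac49e_q^2\bigr)
   \log q,\ \tfrac23e_q\lambda_q\Bigr\}+O(\log N), \]
where $\lambda_q$ is an explicit piecewise linear function of the exponents.
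The two entries of the maximum reflect two competing structures. A Sylow
$q$-subgroup can be chosen in very many ways if no other prime acts on it.
If it is elementary abelian, then the other primes can act on it in very many
ways.

This competition produces a sharp threshold. For every fixed $m>1$, almost all
groups of order $m^n$ are nilpotent. If $a,b\to\infty$, then almost all groups
of order $2^a3^b$ are nilpotent for $2.39\sqrt a\le b\le0.14a^2$, and almost
none is nilpotent for $b\le2.38\sqrt a$ or $b\ge0.141a^2$. For $a\ge b$ we give
a closed asymptotic formula for $f(2^a3^b)$ which remains valid at the
threshold. It accounts for the concentration observed by Eick and Horn.

\section{The results and the general approach}

Throughout, $\pi$ is a fixed finite set of primes, $N=\prod_{p\in\pi}p^{e_p}$
with all $e_p\ge1$, and $\mu=\max e_p$. Thus $\mu$ and $\log N$ have the same
order of magnitude. Implied constants and the positive constants $c,C$ may
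depend on $\pi$, and $c,C$ may change from line to line. We write $d(G)$ for
the minimal number of generators of $G$.

\subsection{The main theorems}

For a vector $\mathbf x=(x_p)_{p\in\pi}$ of non-negative numbers and $q\in\pi$ put
\[ \lambda_q(\mathbf x)=\max_{k\ge1}\ \frac1k\sum_{p\in\pi,\ p\mid q^k-1}x_p\log p,
   \qquad \lambda_q=\lambda_q\bigl((e_p)_{p\in\pi}\bigr). \]
The maximum is attained at some $k=O(1)$. We have $\lambda_q=O(\mu)$, and
$\lambda_q\ge c\mu$ if $e_q<\mu$.

\begin{theorem}\label{main}
For all $N$ as above,
\[ \log f(N)=\sum_{q\in\pi}\max\Bigl\{\bigl(\tfrac2{27}e_q^3-\tfrac49e_q^2\bigr)
   \log q,\ \tfrac23e_q\lambda_q\Bigr\}+O(\log N). \]
\end{theorem}

\begin{theorem}\label{threshold}
For every $\eps>0$ there is a constant $C$ such that the following hold as
$N\to\infty$.
\begin{enumerate}
\item If $e_q^2\log q\ge(9+\eps)\lambda_q$ for all $q\in\pi$, then almost all
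groups of order $N$ are nilpotent. Equivalently, $f(N)\sim\prod_q f(q^{e_q})$.
\item If $q\in\pi$ satisfies $e_q^2\log q\le(9-\eps)\lambda_q$, then in almost
all groups of order $N$ a Sylow $q$-subgroup $S$ has $|\Phi(S)|\le q^C$. If also
$e_q>C$, then almost no group of order $N$ is nilpotent.
\end{enumerate}
\end{theorem}

A sequence $N\to\infty$ is \emph{separated} if $\pi=\beta\cup\sigma$, where
$e_p/\sqrt\mu\to\infty$ for $p\in\beta$ and $e_q/\sqrt\mu$ is bounded for
$q\in\sigma$. Every sequence $N\to\infty$ has a separated subsequence. A
$p$-group has \emph{$p$-class at most two} if its Frattini subgroup is central
and elementary abelian. Put
\[ g_p(n,d)=\frac{p^{(n-d)d(d+1)/2}}{|\GL(d,p)|\,|\GL(n-d,p)|}. \]
For $\bd=(d_p)_{p\in\beta}$ let $h(m,\bd)$ be the number of groups of order $m$
with an action of $\prod_{p\in\beta}C_p^{d_p}$, counted up to equivariant
isomorphism.

\begin{theorem}\label{structure}
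Consider a separated sequence and let $m=\prod_{q\in\sigma}q^{e_q}$. Almost all
groups of order $N$ have the form $K\rtimes B$, where $|K|=m$, the group $B$ is
a direct product of $p$-groups of $p$-class two, and $\Phi(B)$ centralizes $K$.
Moreover,
\[ f(N)\sim\sum_{\bd}h(m,\bd)\prod_{p\in\beta}g_p(e_p,d_p), \]
where $\bd$ runs over the integer vectors with $|d_p-2e_p/3|\le\sqrt{e_p}$ for
all $p\in\beta$.
\end{theorem}

The proofs embed a group $G$ in the product of its quotients $G/O_{q'}(G)$.
Section \ref{pgroups} shows that few $q$-groups admit coprime automorphisms.
Section \ref{reduced} uses this to count the possible quotients, and Section
\ref{order} counts the ways of combining them. The rarity of coprime
automorphisms and of non-trivial fusion has precedents in \cite{HM,HP}, where
$p$-groups are counted by rank and $p$-class rather than by order. For the
threshold we need the correct rate of decay in terms of the acting group.

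\subsection{Background results}

\begin{theorem}[Su--Xia]\label{sx}
Let $p$ be a fixed prime.
\begin{enumerate}
\item $\log_pf(p^n)=\frac2{27}n^3-\frac49n^2+O(n)$.
\item For large $n$, at most $f(p^n)p^{-n^2/300}$ groups of order $p^n$ have
$p$-class greater than two.
\item For each $\eta>0$ there is $\delta>0$ such that, for large $n$, at most
$p^{(2/27-\delta)n^3}$ groups $P$ of order $p^n$ have $|d(P)-2n/3|\ge\eta n$.
\item Uniformly for $n/2\le d\le3n/4$, there are $(1+o(1))g_p(n,d)$ groups $P$
of order $p^n$ and $p$-class two with $d(P)=d$. For all but a proportion $o(1)$
of them, $\Aut(P)$ acts trivially on $P/\Phi(P)$.
\end{enumerate}
\end{theorem}

Parts (a)--(c) are in \cite[Theorems 1.2 and 1.3, Proposition 3.5]{SX}, and (d)
follows from \cite[Lemma 2.7, Corollary 3.4]{SX}. See also \cite{LQ} for (a) and
a form of (b). From (a) we obtain, for $0\le s\le n$ and $\Delta=d-2n/3$,
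\begin{align}
\log_pf(p^{n-s})&=\log_pf(p^n)-\tfrac2{27}\bigl(n^3-(n-s)^3\bigr)+O(sn),\label{drop}\\
\log_pg_p(n,d)&=\log_pf(p^n)-\tfrac12\Delta^2(d+n/3)+O(n+n|\Delta|).\label{gauss}
\end{align}

Let $P$ be a non-abelian $p$-group. Commutation induces an alternating map from
$P/\Phi(P)$ to $P'/(P')^p\gamma_3(P)$. Its \emph{Sims rank} is the least
dimension of a subspace on which its values span the target. The following is
\cite[Proposition 3.8, Corollary 5.3, Proposition 5.5]{BNV}.

\begin{theorem}[Sims]\label{sims}
Let the two spaces have dimensions $d$ and $r$ and let the Sims rank be $s$.
Then $s\le r+1$, and there are $s$ elements, independent modulo $\Phi(P)$, which
generate a subgroup $H$ with $H'=P'$. The number of surjections
$\Lambda^2\F_p^d\to\F_p^r$ of Sims rank $s$ is at most
$p^{d^2(r-s+1)/2+O((d+r)^{8/3})}$.
\end{theorem}

The classification of finite simple groups enters through the next theorem.

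\begin{theorem}\label{cfsg}\leavevmode
\begin{enumerate}
\item {\rm(Pyber \cite{Pyb})} At most $\exp(O(\log^2 M))$ groups of order $M$
have prescribed Sylow subgroups.
\item There are only finitely many quasisimple $\pi$-groups.
\item {\rm(Babai, Cameron and P\'alfy \cite{BCP})} A $\pi$-group which acts
faithfully and irreducibly on an elementary abelian $\pi$-group $W$ has order
at most $|W|^C$.
\end{enumerate}
\end{theorem}

We also use Tate's theorem \cite[IV.4.7]{Hup}: if $S$ is a Sylow $q$-subgroup
of $G$ and $M\unlhd G$ satisfies $M\cap S\le\Phi(S)$, then $M$ has a normal
$q$-complement.

Standard facts on coprime action and the following elementary bounds are used
without comment. The $\pi$-part of $n!$ and the $(\pi\setminus\{q\})$-part of
$|\GL(n,q)|$ are at most $C^n$. A group of order at most $C^n$ has
$\exp(O(n^2))$ subgroups and automorphisms. A $q$-group of order at most $q^n$
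has $q^{O(jn)}$ subgroups of index at most $q^j$, and hence $q^{O(jn)}$
automorphisms which centralize such a subgroup. A given $q$-group has index
$q^j$ in at most $q^{jn^2}$ groups of order $q^n$.

\section{Groups of prime power order}\label{pgroups}

In this section $q\in\pi$ is fixed, $0<\eps<1/10$, and $n$ is large in terms of
$\eps$. Constants in terms such as $O(\eps n^2)$ do not depend on $\eps$. A
family of $q$-groups is \emph{thin} if, for some $\delta>0$ and all large $n$,
it has at most $q^{(2/27-\delta)n^3}$ members of order $q^n$. For a $q'$-group
$Y$ let $k(Y)$ be the least dimension of a faithful $\F_qY$-module. If $Y$ is a
$\pi$-group, then $|Y|\le C^{k(Y)}$.

\subsection{Generic groups}

For a group $P$ of order $q^n$ put $V=P/\Phi(P)$ and
$Z=\Omega_1(Z(P))\cap P'$. A \emph{symmetry} of $P$ is a pair
$(\alpha,\alpha')\in\Aut(P/Z)\times\Aut(P')$ with
$\alpha'([x,y])=[\alpha x,\alpha y]$ for all $x,y\in P/Z$, where commutators are
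taken in $P$. A symmetry is determined by $\alpha$, and it acts on $V$. Every
automorphism induces a symmetry. We call $P$ \emph{$\eps$-generic} if
\begin{enumerate}[label={\rm(G\arabic*)}]
\item $|d(P)-2n/3|\le\eps n$ and $|\Phi(P):Z|\le q^{\eps n}$;
\item every symmetry $\alpha$ has an eigenspace of codimension at most $\eps n$
in $V$;
\item if $y$ is an automorphism of order prime to $q$ and $\chi(y)$ is the
eigenvalue in (G2), then the $\chi(y)^2$-eigenspace of $y$ in $Z$ has
codimension at most $\eps n$.
\end{enumerate}
Any three subspaces of codimension at most $\eps n$ in $V$ meet non-trivially.
Hence $\chi$ is well defined and is a homomorphism to $\F_q^*$. A related
estimate for alternating tensors is \cite[Lemma 3.2]{SX}. Here we need groups of
every class.

\begin{theorem}\label{generic}
The groups which are not $\eps$-generic form a thin family.
\end{theorem}

\begin{proof}
Let $\eta>0$ be small in terms of $\eps$. By Theorem \ref{sx}(c) we may assume
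that $P$ is non-abelian and that $d=d(P)$ satisfies $|d-2n/3|\le\eta n$. Put
$m=n-d$, so that $d^2m/2\le2n^3/27$. Take $r,s$ and
$H=\langle x_1,\dots,x_s\rangle$ from Theorem \ref{sims}, and extend to a minimal
generating set $x_1,\dots,x_d$ in any way. For $i\ge s$ the subgroup
$P_i=\langle x_1,\dots,x_i\rangle$ contains $P'$.

We describe $P$ as follows. First we give $H$ with its generators. Then, for
$i=s+1,\dots,d$, we give $c_{ji}=[x_j,x_i]\in H'$ for $j=1,\dots,i-1$, followed by
the order of $x_i$ modulo $P_{i-1}$ and the corresponding power of $x_i$. The
orders and powers have $q^{O(n^2)}$ values in all. When we reach $c_{ji}$ with
$j>s$, we know $P_{i-1}$ and the action of $x_i$ on $P_{j-1}$.

A normal subgroup of index $q^l$ in a free pro-$q$ group of rank $s$ has
$s(l+1)$ normal generators: passing to index $q^{l+1}$ replaces one normal
generator by its $q$th power and $s$ commutators. So each central step in the
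construction of $H$ with its generators allows at most $q^{s(s+m)}$ choices.

\emph{Large Sims rank.} Let $R=(P')^q\gamma_3(P)$, so $|R|\le q^{m-r}$. The
alternating map determines $P/R$ with its generators up to $q^{O(n^2)}$ choices.
Then $H$ has at most $q^{s(s+m)(m-r)}$ values and each $c_{ji}$ has at most
$q^{m-r}$. Since $r\ge s-1$, Theorem \ref{sims} bounds the logarithm to base $q$
of the number of groups by
\[ \tfrac12d^2m-s\bigl(\tfrac12d^2-m^2\bigr)+O(n^{8/3})
   \le\tfrac2{27}n^3-\tfrac1{10}sn^2+O(n^{8/3}). \]
Thus the groups with $s>\eta n$ form a thin family.

\emph{Small Sims rank.} Let $s\le\eta n$, so that $H$ has at most $q^{\eta n^3}$
values. We treat five cases. In each we choose suitable generators and supply
additional data with $q^{O(n^2)}$ values. For at least $\gamma n^2$ pairs
$(j,i)$, this leaves at most $q^{m-\gamma n}$ values for $c_{ji}$, where
$\gamma>0$ depends only on $\eps$. The case then contains at most
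$q^{(2/27+\eta-\gamma^2)n^3+O(n^2)}$ groups, and it is thin if $\eta<\gamma^2/2$.
Put $Z_0=Z(P)\cap P'$ and $\theta=\eps/3$.

{\bf Case 1:} $|\Phi(P):P'|>q^{\theta n}$. Every $c_{ji}$ has at most
$q^{m-\theta n}$ values.

{\bf Case 2:} $|P':Z_0|>q^{\theta n}$. Let $u=s+\lceil\theta n\rceil$. Order the
generators greedily so that $|P':C_{P'}(P_u)|\ge q^{\theta n}$. For $u<j<i$ the
actions of $x_j$ and $x_i$ on $P_u$ are known. They determine $c_{ji}$ modulo
$C_{P'}(P_u)$.

{\bf Case 3:} $|Z_0:Z|>q^{\theta n}$ and Case 1 does not hold. We can arrange
that $x_j^q\in P'$ for all but $\theta n$ indices $j>s$. Supply $Z_0$. For these
$j$ and $i>j$, the element $(x_jc_{ji})^q=(x_j^q)^{x_i}$ is known. Multiplying
$c_{ji}$ by $z\in Z_0$ multiplies the left side by $z^q$. Hence each coset of
$Z_0$ contains at most $|Z|$ admissible values.

{\bf Case 4:} a symmetry $(\alpha,\alpha')$ violates (G2). Choose
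$v_1,\dots,v_u\in V$, with $u$ maximal, such that the $v_l$, the $\alpha v_l$ and
the images of $x_1,\dots,x_s$ are independent. Let $W$ be their span. By
maximality $\alpha v\in W+\langle v\rangle$ for all $v\notin W$. So on a
complement of $W$ the map $\alpha$ is a scalar $\chi$ modulo $W$, and
$\alpha-\chi$ has rank at most $2(s+2u)$. This gives $u\ge\eps n/5$. Let
$x_{s+l}$ lift $v_l$, take $x_{s+u+l}\in\alpha(x_{s+l}Z)$, and supply $\alpha'$.
Then $c_{s+u+l,\,s+u+l'}=\alpha'(c_{s+l,\,s+l'})$ is determined for $l<l'\le u$.

{\bf Case 5:} (G2) holds and $y$ violates (G3). Choose a positive integer
$a\equiv\chi(y)\bmod q$ with $a^{q-1}\equiv1\bmod q^n$. By coprime action on
$P/P'$ we can arrange that $y(x_j)=x_j^aw_j$ with $w_j\in P'$ for all but
$\eps n$ indices $j>s$. Supply $a$, $Z$, the $w_j$ and $y|_{P'}$. For two such
indices,
\[ y(c_{ji})=[x_j^aw_j,\,x_i^aw_i]. \]
The right side expands into known elements and $a^2$ conjugates of $c_{ji}$ under
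known automorphisms of $P'$. Multiplying $c_{ji}$ by $z\in Z$ multiplies the
two sides by $y(z)$ and $z^{a^2}$. Hence each coset of $Z$ contains at most
$|Z|q^{-\eps n}$ admissible values.

A group which belongs to none of the five cases is $\eps$-generic.
\end{proof}

\begin{lemma}\label{props}
Let $P$ be $\eps$-generic of order $q^n$.
\begin{enumerate}
\item $P$ has $q^{O(\eps n^2)}$ symmetries, and $\Aut(P)$ has $q^{O(\eps n^2)}$
conjugacy classes of $q'$-elements.
\item A $q'$-automorphism $y$ with $\chi(y)=1$ satisfies
$|P:C_P(y)|\le q^{3\eps n}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By (G2) the symmetries induce $q^{O(\eps n^2)}$ maps on $V$, and at most
$|\Phi(P):Z|^{d(P)}$ of them induce the identity. Two $q'$-automorphisms with
the same action on $V$ are conjugate by the Schur--Zassenhaus theorem.\\
(b) By coprime action the index is the product of the corresponding indices in
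$V$, $\Phi(P)/Z$ and $Z$.
\end{proof}

\subsection{Small groups of automorphisms}

We first treat automorphisms with $\chi\ne1$. The idea is to vary the power map
while keeping all commutators.

\begin{lemma}\label{scalar}
At most $f(q^n)q^{-(2/9-O(\eps))n^2}$ groups of order $q^n$ are $\eps$-generic and
have a $q'$-automorphism $y$ with $\chi(y)\ne1$.
\end{lemma}

\begin{proof}
Represent $\tau\in\Ext(V,Z)\cong\Hom(V,Z)$ by a normalized symmetric cocycle.
Let $P_\tau$ be the set $P$ with the product $g\circ h=gh\,\tau(g\Phi(P),h\Phi(P))$.
The groups $P_\tau$ all have the same commutator map, Frattini subgroup, subgroup
$Z$ and quotient $P/Z$. Hence the families $\{P_\tau\}_\tau$ partition the
isomorphism types of order $q^n$. It suffices to bound the proportion of groups
in question in the family of an $\eps$-generic group $P$.

The extension classes of the $P_\tau$ form a coset $\Omega$ of the image $T$ of
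$\Ext(V,Z)$ in $H^2(P/Z,Z)$. Inflation from $V$ to $P/Z$ has a kernel of order at
most $|\Hom(\Phi(P)/Z,Z)|$. So (G1) gives $|\Omega|\ge q^{(2/9-O(\eps))n^2}$.
An isomorphism $P_\tau\to P_{\tau'}$ induces a symmetry of $P$ which carries
one class to the other. By Lemma \ref{props}(a), the family contains at least
$q^{(2/9-O(\eps))n^2}$ isomorphism types.

Suppose that $P_\tau$ is $\eps$-generic and has an automorphism $y$ as in the
statement. Its class is fixed by the symmetry induced by $y$. The fixed points
of this symmetry in $\Omega$ form a coset of $C_T(y)$. As $\chi(y)\ne\chi(y)^2$,
conditions (G2) and (G3) give
$|C_T(y)|\le|\Hom_{\langle y\rangle}(V,Z)|\le q^{2\eps n^2}$. Summing over the
symmetries, we find only $q^{O(\eps n^2)}$ such members of the family.
\end{proof}

Automorphisms with $\chi=1$ produce elements with small conjugacy classes. The
next lemma shows that such elements add little to the count.

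\begin{lemma}\label{removal}
Let $1\le u\le n$. Consider the groups $S$ of order $q^n$ which have a
homomorphism $\psi\colon S\to C_q\wr\Sym(u)$ and elements $x_1,\dots,x_u$ with
$|S:C_S(x_i)|\le q^{\eps n}$ that map to the standard generators of the base
group. There are at most $f(q^{n-u})q^{O(\eps un^2)}$ such groups.
\end{lemma}

\begin{proof}
Let $M=\ker\psi$, and let $B$ and $S_0$ be the preimages of the base group and of
$\Sym(u)$. Then $S=BS_0$, $B\cap S_0=M$ and $|S_0|=q^{n-u}$. Choose $S_0$, and
choose its permutation action by giving a point stabilizer $S_i$ for each orbit.
The stabilizers have index at most $n$, so they allow $q^{O(\eps un^2)}$ choices.
They determine $M$. For $j$ in the orbit of the representative $i$, fix
$g_j\in S_0$ taking $i$ to $j$. We may assume that $x_j=x_i^{g_j}$.

We obtain $B$ from $M$ by adjoining $x_1,\dots,x_u$ in turn. Each step needs a
$q$th power and an automorphism which centralizes a subgroup of index at most
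$q^{\eps n}$. This gives $q^{O(\eps n^2)}$ choices per step.

The action of $S_i$ on $\langle M,x_i\rangle$ is determined by $C_{S_i}(x_i)$ and
the images of $x_i$ under at most $\eps n$ further generators. This gives
$q^{O(\eps n^2)}$ choices per orbit. For $g\in S_0$ write $g_jg=hg_l$ with
$h\in S_i$, and let $x_i^h=x_iw$ with $w\in M$. Then $x_j^g=x_lw^{g_l}$. So the
action of $S_0$ on $B$ is determined, and hence so is $S$.
\end{proof}

In particular, the lemma applies to $u$ elements with small classes which are
independent modulo $\Phi(S)$.

\begin{lemma}\label{smallk}
Fix $k\ge1$. For large $n$, at most $f(q^n)q^{-(1/9-O(\eps))kn^2}$ groups $S$ of
order $q^n$ are $\eps$-generic and have a $q'$-subgroup $E\le\Aut(S)$ with $k(E)=k$.
\end{lemma}

\begin{proof}
We may assume that $\eps$ is small. Let $E_0=E\cap\ker\chi$. If $E_0=1$, then
$k=1$ and Lemma \ref{scalar} applies. Otherwise $[V,E_0]\ne0$, and $E$ is faithful
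on the sum of $[V,E_0]$ and the one-dimensional module $\chi$. Hence
$\dim[V,E_0]\ge u$, where $u=\max\{1,k-1\}\ge k/2$. The space $[V,E_0]$ is spanned
by the images of the elements $g^{-1}g^y$ with $g\in S$ and $y\in E_0$. Such an
element is centralized by $C_S(y)\cap C_S(y)^g$, which has index at most
$q^{6\eps n}$. Now apply Lemma \ref{removal} and \eqref{drop}.
\end{proof}

\subsection{Large groups of automorphisms}

Here we build a group through central extensions which respect the action, in
the spirit of the descendant construction of \cite{EH}. Let a $q'$-group $Y$ act
on a $q$-group $X$. Let $U$ be the direct sum of the factors of a $Y$-invariant
central series with irreducible factors, and let $U_+=[U,Y]$. For an
$\F_qY$-module $W$, the space $H^2(X,W)^Y$ classifies the central extensions of
$X$ by $W$ with compatible $Y$-action.

\begin{lemma}\label{cohom}\leavevmode
\begin{enumerate}
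\item $\dim H^2(X,W)^Y\le\dim\Hom_Y(U\oplus(U\otimes U),W)$.
\item The kernel of the restriction $H^2(X,\F_q)^Y\to H^2(C_X(Y),\F_q)$ has
dimension at most $\dim\Hom_Y(U_+\otimes U_+,\F_q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be the last non-trivial term of the series, and let $\tilde A$ be its
preimage in an extension. Commutation gives a $Y$-map $A\otimes X/\Phi(X)\to W$.
If it vanishes, then $\tilde A$ is central, and taking $q$th powers gives a
$Y$-map $A\to W$. Both maps are linear in the extension class. If both vanish,
then $W$ has a $Y$-invariant complement in $\tilde A$, so the class is inflated
from $X/A$. Induction gives (a).

For (b), consider extensions which split over $C_X(Y)$. If $Y$ acts non-trivially
on $A$, then the second map is zero and the first factors through
$A\otimes[X/\Phi(X),Y]$. If the first vanishes, then the class comes from one on
$X/A$ which splits over $C_{X/A}(Y)\cong C_X(Y)$.

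If $Y$ acts trivially on $A$, then the first map vanishes on
$A\otimes[X/\Phi(X),Y]$ by invariance, and on the image of $C_X(Y)$ by the
splitting. So $\tilde A$ is central. The image of $A$ under the splitting is a
central subgroup fixed by $Y$. Factoring it out shows again that the class comes
from one which splits over $C_{X/A}(Y)$. Thus only non-trivial factors $A$
contribute, and induction gives (b).
\end{proof}

By (a), for given $Y$ and a given sequence of factors with sum $U$, the number of
groups $X$ with $Y$-action is at most
\begin{equation}\label{count}
q^{\dim\Hom_Y(U\oplus(U\otimes U),\,U)}.
\end{equation}
If every irreducible module occurs at most $l$ times in $W$, then
$\dim\Hom_Y(M,W)\le l\dim M$ for every module $M$.

\begin{theorem}\label{largek}\leavevmode
\begin{enumerate}
\item Let $k\le0.9n$. Consider the $\pi$-groups $SY$, where $|S|=q^n$ and $Y$ is a
$q'$-group with $k(Y)\ge k$, such that $Y$ acts faithfully on a normal
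$q$-subgroup $Q$ and $QY\unlhd SY$. At most $f(q^n)q^{-0.08kn^2+O(n^2)}$ groups $S$
occur.
\item At most $q^{(n-k)^3+O(n^2)}$ groups of order $q^n$ admit a faithful action
of a $(\pi\setminus\{q\})$-group $Y$ with $k(Y)=k$.
\end{enumerate}
\end{theorem}

\begin{proof}
In both parts $Y$ embeds in $\GL(n,q)$. So $|Y|\le C^n$, and its Sylow subgroups
have $\exp(O(n^2))$ possible types. By Theorem \ref{cfsg}(a), so has $Y$. There
are $\exp(O(n^2))$ sequences of at most $n$ irreducible $\F_qY$-modules.

(a) Put $\eps=10^{-4}$. Let $U$ be the sum of the factors of the lower
exponent-$q$ central series of $Q$. Call a non-trivial irreducible $Y$-module
heavy if it occurs more than $\eps n$ times in $U$. The distinct heavy modules
have total dimension less than $1/\eps$. Replace $Y$ by their common kernel and
repeat. Each step raises $\dim C_U(Y)$ by more than $\eps n$. So we reach a
subgroup $Y_1$ of bounded index without heavy modules. At every step the original
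group $SY$ permutes the heavy modules, and hence $QY_1\unlhd SY$. The group $Y$ is
faithful on $[U,Y_1]\oplus\F_q[Y/Y_1]$, so that
\[ s:=\dim[U,Y_1]\ge k-O(1). \]
We now write $Y$ for $Y_1$.

Let $S_0=N_S(Y)$ and $Q_0=C_Q(Y)$. The Frattini argument gives $S=QS_0$. We have
$Q\cap S_0=Q_0$ and $|S_0|=q^{n-s}$. Choose $S_0$. Then choose the group $S_0Y$,
the subgroup $Q_0$, the irreducible factors of a $Y$-invariant central series of
$Q$, and the series induced on $Q_0$ with generators for its factors. By Theorem
\ref{cfsg}(a) this allows $f(q^{n-s})q^{O(n^2)}$ choices.

Construct the quotients $X$ of $Q$ along the series, each with an identification
of $C_X(Y)$ with the corresponding quotient of $Q_0$. By Lemma \ref{cohom}(a),
the steps with non-trivial factors contribute at most
\[ \dim\Hom_Y(U\oplus(U\otimes U),U_+)\le\eps n(s+2sn)\le3\eps sn^2 \]
to the exponent of $q$, since $C_U(Y)$ and its tensor square contribute nothing.
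At a step with trivial factor the restriction to $C_X(Y)$ is prescribed. By Lemma
\ref{cohom}(b) there are at most $q^{\eps sn}$ classes, and at most $q^n$ ways to
extend the identification.

It remains to choose the action on $Q$ of at most $n$ generators of $S_0$. Two
choices for one generator differ by an automorphism of $Q$ which commutes with
$Y$ and centralizes $Q_0$. Along the lower exponent-$q$ central series, such an
automorphism is specified by $Y$-maps from $[Q/\Phi(Q),Y]$ to the successive
factors. So there are at most $|\Hom_Y(U_+,U_+)|\le q^{\eps sn}$ of them.

These data determine $S$, and they have at most
$f(q^{n-s})q^{5\eps sn^2+O(n^2)}$ values. The claim follows from \eqref{drop} and
the inequality
\[ \tfrac2{27}\bigl(1-(1-x)^3\bigr)-5\eps x\ge0.08\min\{x,0.9\}\qquad(0\le x\le1). \]

(b) Write $U=U_1\oplus U_2$, where $U_1$ contains each constituent of $U$ exactly
once. Then $U_1$ is faithful, so $\dim U_2\le n-k$. By semisimplicity and duality,
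$\dim\Hom_Y(U_a\otimes U_b,U_c)\le n^2$ whenever one of $a,b,c$ is $1$. The
remaining term has dimension at most $(n-k)^3$. Now apply \eqref{count}.
\end{proof}

\section{Reduced groups}\label{reduced}

A $\pi$-group $L$ is \emph{$q$-reduced} if $O_{q'}(L)=1$. In this section $L$ is
$q$-reduced and has a Sylow $q$-subgroup $S$ of order $q^n$. Put $Q=O_q(L)$ and
$H=L/Q$. We count these groups by the two invariants
\[ t(L)=\lceil\log|H|\rceil\quad\text{and}\quad k(L)=k(A(L)),
   \quad\text{where } A(L)=N_L(S)/SC_L(S). \]
We have $t(L)=0$ if and only if $L=S$. The $q'$-group $A(L)$ lifts to a subgroup
of $\Aut(S)$. Thus $k(L)\le d(S)$. Also $|A(L)|\le|H|$.

Let $Y$ be a complement to $Q$ in the preimage of $O_{q'}(H)$. It is faithful on
$Q$, because $C_Y(Q)\le O_{q'}(L)$. Let $T_1,\dots,T_u$ be the components of $H$
whose order is divisible by $q$.

\begin{lemma}\label{sizes}\leavevmode
\begin{enumerate}
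\item $|L|\le C^n$ and $t(L)=O(k(Y)+u)$.
\item For given $S$ there are $\exp(O(n^2))$ groups $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) In a $\pi$-group $X$, the elements which centralize the layer $E(X)$ and all
chief factors inside $F(X)$ form a nilpotent normal subgroup, since
$C_X(F^*(X))\le F(X)$. Theorem \ref{cfsg}(b),(c) therefore gives
$|X|\le|F^*(X)|^C$. Now use $|F^*(L)|\le C^n$ and $|F^*(H)|\le|Y|\,C^u$.\\
(b) For $r\ne q$, a Sylow $r$-subgroup of $L$ embeds in
$\GL(n,q)\times\Aut(E(L)/Z(E(L)))$. There are $(n+1)^{O(1)}$ such products, and
their Sylow $r$-subgroups have order at most $C^n$. So the Sylow $r$-subgroup of
$L$ has $\exp(O(n^2))$ possible types. Apply Theorem \ref{cfsg}(a).
\end{proof}

\begin{lemma}\label{components}
For large $n$ and given $u\ge1$, at most $f(q^n)\exp(-cun^2)$ groups $S$ occur.
\end{lemma}

\begin{proof}
Fix a small $\eps$ and put $\bar S=S/Q$. Let $Q_i$ be the preimage of
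$C_{\bar S}(T_i)$. It has index $O(n)$ in $S$. By Theorem \ref{generic}, the groups
$S$ for which some $Q_i$ is not $\eps$-generic form a thin family. As $u\le n$, we
may discard them.

The preimage of $T_i$ normalizes $Q_i$, and $\chi$ is trivial on it because $T_i$
is perfect. Each element of $T_i$ is a product of boundedly many $q'$-elements.
Lifting these and using Lemma \ref{props}(b), we see that each element of
$\bar S\cap T_i$ has a preimage $x\in S$ with $|S:C_S(x)|\le q^{O(\eps n)}$.

Let $D=N_{\bar S}(T_i)$. Apply Tate's theorem to the image of $DT_i$ in
$\Aut(T_i)$ and its normal subgroup of inner automorphisms. This gives a
homomorphism $D\to C_q$ which is non-trivial on $\bar S\cap T_i$ and trivial on
$C_{\bar S}(T_i)$. Induce it to $\bar S$, for one $i$ in each orbit of $\bar S$ on
the components. We obtain a homomorphism $S\to C_q\wr\Sym(u)$. Distinct components
commute, so $\bar S\cap T_j$ maps onto the $j$th factor of the base group. Lemma
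\ref{removal} and \eqref{drop} now give the bound.
\end{proof}

We combine these results into the estimate on which the main theorems rest.

\begin{theorem}\label{local}
There are $c,C>0$ such that the following hold for the $q$-reduced groups with a
Sylow $q$-subgroup of order $q^n$. In {\rm(a)} and {\rm(b)} we assume that $n$ is large.
\begin{enumerate}
\item For $t\ge1$, at most $f(q^n)\exp(-ctn^2)$ of them have $t(L)=t$.
\item For $1\le k\le n-C$, at most $f(q^n)^{1-k/n}\exp(-cn^2)$ of them have $k(L)=k$.
\item For $0\le k\le n$, at most $f(q^n)^{1-k/n}\exp(O(n^2))$ of them have $k(L)=k$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Large $t$.} By Lemma \ref{sizes}(a), we have $k(Y)\ge ct$ or $u\ge ct$.
Theorem \ref{largek}(a) and Lemmas \ref{components} and \ref{sizes}(b) bound the
number of groups by $f(q^n)\exp(-ctn^2+O(n^2))$. This proves (a) for all $t$ beyond
some constant.

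\emph{Large $k$.} Apply Theorem \ref{largek} to $S\rtimes A(L)$ and use Lemma
\ref{sizes}(b). The number of groups is at most
\[ f(q^n)q^{-0.08kn^2+O(n^2)}\ \text{ if }k\le0.9n,\qquad
   q^{0.01(n-k)n^2+O(n^2)}\ \text{ if }k\ge0.9n. \]
We have $f(q^n)^{1/n}=q^{(2/27+o(1))n^2}$ and $0.01<2/27<0.08$. This proves (c),
and it proves (b) for $K\le k\le n-C$ with suitable constants $K$ and $C$.

\emph{Bounded $t$.} Choose $T$ so large that (a) holds for $t\ge T$ and at most
$f(q^n)q^{-Kn^2}$ groups have $t(L)\ge T$. For $1\le t(L)<T$ the value $k=k(L)$ is
bounded. It suffices to show that there are at most
\begin{equation}\label{bounded}
f(q^n)\,q^{-\max\{k,1\}n^2/10}
\end{equation}
such groups, since $1/10>2/27$. Let $\eps$ be small in terms of $T$. From now on
implied constants may depend on $T$. By Theorem \ref{generic} and Lemma
\ref{sizes}(b) we may assume that $S$ and $Q$ are $\eps$-generic. The action on $Q$
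defines $\chi\colon L\to\F_q^*$. By the Frattini argument there is a $q'$-element
$y\in N_L(S)$ such that $\chi(y)$ generates $\chi(L)$.

We claim that each $S$ belongs to only $q^{O(\eps n^2)}$ groups $L$. Choose the
automorphism of $S$ induced by $y$ up to conjugacy, using Lemma \ref{props}(a).
Then choose $Q$, the group $H$ and the embedding $S/Q\to H$, in $q^{O(n)}$ ways.
The group $H$ is generated by the images of $S$, of $y$, and of boundedly many
$q'$-elements of $\ker\chi$. By Lemma \ref{props}(b), each of the latter acts on
$Q$ in one of $q^{O(\eps n^2)}$ ways. These choices fix the homomorphism
$H\to\Out(Q)$. The group $H^2(H,Z(Q))$ acts regularly on the classes of extensions
with this outer action, and its restriction to the Sylow subgroup $S/Q$ is
injective. So at most one class restricts to $S$, and the claim follows.

If $k\ge1$, then \eqref{bounded} follows from the claim and Lemma \ref{smallk}.
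Let $k=0$. Then $y$ centralizes $S$, so $\chi=1$. The group $O^q(L)$ has no normal
$q$-complement. By Tate's theorem and the focal subgroup theorem there are
$x\in S$ and $g\in L$ with $x^g\in S$ and $x^{-1}x^g\notin\Phi(S)$. Multiplying $g$
on the right by an element of $S$, we may assume that $g$ is a product of at most
$|H|$ elements of order prime to $q$. Then $x^{-1}x^g$ is centralized by
$C_Q(g)\cap C_Q(g)^x$, which has index $q^{O(\eps n)}$ in $S$. Lemma \ref{removal}
with $u=1$ and \eqref{drop} leave at most $f(q^n)q^{-(2/9-O(\eps))n^2}$ groups $S$.
This gives \eqref{bounded}.
\end{proof}

\section{The groups of a given order}\label{order}

We work along a separated sequence, and constants may now depend on it. Put
\[ m_q=\max\{\log f(q^{e_q}),\tfrac23e_q\lambda_q\},\qquad
   M=\exp\Bigl(\sum_{q\in\pi}m_q\Bigr). \]
For $p\in\beta$ we have $\mu=o(e_p^2)$, so eventually $m_p=\log f(p^{e_p})$.

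\subsection{The lower bound}

Let $K$ and $B$ have coprime orders. The isomorphism types of groups $K\rtimes B$
correspond to the orbits of $\Aut(K)\times\Aut(B)$ on $\Hom(B,\Aut(K))$, see
\cite{Tau}. We consider only actions which are trivial on $\Phi(B)$, and only
groups $B$ for which $\Aut(B)$ is trivial on $B/\Phi(B)$. Theorem \ref{sx}(d) gives
\begin{equation}\label{lower}
f(N)\ge(1-o(1))\sum_{\bd}h(m,\bd)\prod_{p\in\beta}g_p(e_p,d_p),
\end{equation}
with $m$ and the range of $\bd$ as in Theorem \ref{structure}.

\begin{lemma}\label{lowerM}
$f(N)\ge M\exp(-O(\mu))$.
\end{lemma}

\begin{proof}
Take $d_p=\lfloor2e_p/3\rfloor$ in \eqref{lower}. By \eqref{gauss} we have
$\log g_p(e_p,d_p)=m_p+O(\mu)$. We count nilpotent groups $K$, one prime
$q\in\sigma$ at a time. The trivial action gives $f(q^{e_q})$ choices for the Sylow
$q$-subgroup.

Alternatively, let $k=O(1)$ attain the maximum in $\lambda_q$. The number $X$ of
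characters $\prod_pC_p^{d_p}\to\F_{q^k}^*$ satisfies
$\log X=\frac23k\lambda_q-O(\sqrt\mu)$. Take the sum of $l=\lfloor e_q/k\rfloor$ such
characters and a trivial module as a module structure on $\F_q^{e_q}$. The module
determines the characters up to order and Galois conjugacy. So there are at least
$X^l/(l!\,k^l)=\exp(\frac23e_q\lambda_q-O(\mu))$ choices.
\end{proof}

\subsection{The upper bound}

For $G$ of order $N$ put $L_q=G/O_{q'}(G)$, $t_q=t(L_q)$ and $k_q=k(L_q)$. By Lemma
\ref{sizes}(a) we have $t_q=O(e_q)$, and there is $C_0$ with
$|L_q|\le\exp(C_0\sqrt\mu)$ for $q\in\sigma$. For $p\in\beta$ call $L_p$
\emph{regular} if it is a $p$-group of $p$-class two with
$e_p/2\le d(L_p)\le3e_p/4$, and all its quotients of order at most
$\exp(C_0\sqrt\mu)$ are elementary abelian. Let $\rho$ be the set of $p\in\beta$
with $L_p$ regular. For $p\in\rho$ put $d_p=d(L_p)$ and $\Delta_p=d_p-2e_p/3$. The
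other entries of $\bd$ are zero.

\begin{lemma}\label{glue}
The number of groups $G$ with given $(L_q)_{q\in\pi}$ is at most
\[ \prod_{p\in\beta\setminus\rho}\exp\bigl(C\mu t_p+Ce_p\sqrt\mu\bigr)
   \prod_{q\in\sigma}\exp\bigl(k_q\lambda_q(\bd)+Ct_q\sqrt\mu\bigr). \]
\end{lemma}

\begin{proof}
The group $G$ has a normal $p$-complement for each $p\in\rho$. Hence
$G=G_0\rtimes B$ with $B\cong\prod_{p\in\rho}L_p$. For $q\notin\rho$ choose a
$B$-invariant Sylow $q$-subgroup $P_q$ of $G_0$. We may assume that $P_q$ maps
isomorphically onto a fixed Sylow subgroup $S_q$ of $L_q$. Now $G$ embeds in
$\prod_qL_q$ and is generated by $B$ and the $P_q$. So $G$ is determined by the
maps $B\to L_q$ and $P_p\to L_q$ for distinct $p,q\notin\rho$. If $t_q=0$, then
these maps to $L_q$ are trivial. We consider those $q$ with $t_q\ge1$.

The map $P_p\to L_q$ is onto a Sylow subgroup. So it has at most
$|L_q|\exp(e_pt_q)$ values. The logarithm of this bound is $O(\mu t_q)$ if
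$q\in\beta$, is $O(e_p\sqrt\mu)$ if $q\in\sigma$ and $p\in\beta$, and is
$O(t_q\sqrt\mu)$ if $p,q\in\sigma$.

Next choose the induced maps $B\to A(L_q)$. For $q\in\beta$ there are
$\exp(O(\mu t_q))$ of them. For $q\in\sigma$, regularity shows that the image has
the form $E=\prod_pC_p^{r_p}$. It is one of $\exp(O(t_q^2))$ subgroups of $A(L_q)$.
Decompose a faithful $E$-module of dimension $k_q$ into irreducible modules of
dimensions $l_i$. On the $i$th of these, $E$ acts as a cyclic group of order
dividing $q^{l_i}-1$. Thus $r_p$ is at most the number of $i$ with $p\mid q^{l_i}-1$,
and
\[ \log|\Hom(B,E)|=\sum_pr_pd_p\log p\le\sum_il_i\lambda_q(\bd)=k_q\lambda_q(\bd). \]

Let $\bar B$ be the image of $B$ in $\prod_{q\notin\rho}A(L_q)$. The kernel of
$B\to\bar B$ centralizes every $P_q$, and hence $G_0$. It is therefore a normal
$\rho$-subgroup of $G$, and every map $B\to L_q$ with $q\notin\rho$ factors through
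$\bar B$. Sylow subgroups again map onto Sylow subgroups, and
$\log|\bar B|\le\sum_rt_r$. So $\bar B\to L_q$ has $\exp(O(e_q+t_q\sum_rt_r))$
values. Since $t_r=O(\mu)$ for all $r$ and $t_r=O(\sqrt\mu)$ for $r\in\sigma$, all
factors fit into the stated bound.
\end{proof}

\begin{lemma}\label{irregular}
For $p\in\beta$, the sum of $\exp(C\mu t(L)+Ce_p\sqrt\mu)$ over the non-regular
candidates $L$ for $L_p$ is at most $f(p^{e_p})\exp(-ce_p^2)$.
\end{lemma}

\begin{proof}
Write $n=e_p$, so $\mu=o(n^2)$. Theorem \ref{local}(a) deals with $t(L)\ge1$.
Theorem \ref{sx}(b),(c) deals with the $p$-groups of the wrong class or generator
number. There remain groups $L$ of $p$-class two with a quotient $X$ of order
$p^{o(n)}$ which is not elementary abelian. We may assume that $|\Phi(X)|=p$. Take
$z\in\Phi(L)$ with non-trivial image in $X$. Then $L$ is the fibre product of
$L/\langle z\rangle$ and $X$ over $X/\Phi(X)$. This gives at most
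$f(p^{n-1})p^{o(n^2)}$ groups, and \eqref{drop} completes the proof.
\end{proof}

For $q\in\sigma$ let
\[ w_q(\bd)=\sum_L\exp\bigl(k(L)\lambda_q(\bd)+Ct(L)\sqrt\mu\bigr), \]
where $L$ runs over the candidates for $L_q$ and $C$ is as in Lemma \ref{glue}. Put
$D=\sum_{p\in\rho}|\Delta_p|$. Then $\lambda_q(\bd)\le\frac23\lambda_q+O(D)$. By
Theorem \ref{local}(c), the terms with $k(L)=k$ contribute at most
\begin{equation}\label{chord}
\exp\Bigl(\bigl(1-\tfrac k{e_q}\bigr)\log f(q^{e_q})+\tfrac23k\lambda_q
   +O(\mu+D\sqrt\mu)\Bigr)
\end{equation}
to $w_q(\bd)$. The main part of the exponent is linear in $k$, so it is at most
$m_q$. We now sum Lemma \ref{glue} over all $(L_q)$, using Lemma \ref{irregular},
Theorem \ref{sx}(d) and \eqref{gauss}. As $\sqrt\mu=o(e_p)$ for $p\in\rho$, the
quadratic term in \eqref{gauss} absorbs $O(D\sqrt\mu)$ up to $O(\mu)$. The number
of groups $G$ with given $\rho$ and $\bd$ is therefore at most
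\begin{equation}\label{upper}
M\exp\Bigl(O(\mu)-c\sum_{p\in\beta\setminus\rho}e_p^2-c\sum_{p\in\rho}e_p\Delta_p^2\Bigr).
\end{equation}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem \ref{main}]
There are $\mu^{O(1)}$ pairs $(\rho,\bd)$. So \eqref{upper} and Lemma \ref{lowerM}
give $\log f(N)=\log M+O(\mu)$ along every separated sequence. If the ratio
$|\log f(N)-\log M|/\mu$ were unbounded over all $N$, it would tend to infinity
along a separated sequence. Hence it is bounded. Now insert Theorem \ref{sx}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{structure}]
Compare \eqref{upper} with Lemma \ref{lowerM}. Since $\mu=o(e_p^2)$ for $p\in\beta$,
almost all $G$ have $\rho=\beta$ and $|\Delta_p|\le\sqrt{e_p}$ for all $p\in\beta$.
Such a group is $K\rtimes B$ with $B\cong\prod_{p\in\beta}L_p$. By regularity,
$\Phi(B)$ is trivial in every $L_q$ with $q\in\sigma$. So it lies in $O_\beta(G)$ and
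centralizes $K$. Theorem \ref{sx}(d) now gives the upper bound which matches
\eqref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{threshold}]
(a) It suffices to treat separated sequences. As just shown, we may restrict to
$\rho=\beta$ and $d_p=(2/3+o(1))e_p$. By Lemma \ref{glue} it is then enough to
prove that $w_q(\bd)\le(1+o(1))f(q^{e_q})$ for each $q\in\sigma$.

Write $n=e_q$ and $F=f(q^n)$. The hypothesis gives $n^2\ge c\mu$. As
$\frac23\cdot\frac19=\frac2{27}$, it also gives a fixed $\eta>0$ such that eventually
\[ \lambda_q(\bd)\le(\tfrac23+o(1))\lambda_q\le(1-\eta)^2\,\frac{\log F}n. \]
Let $\nu(k,t)$ be the number of $L$ with $k(L)=k$ and $t(L)=t\ge1$. Theorem
\ref{local} gives both $\nu(k,t)\le F^{1-(1-\eta)k/n}$ and
$\nu(k,t)\le F\exp(-ctn^2)$. Their geometric mean with weights $1-\eta$ and $\eta$
yields
\[ \nu(k,t)\exp(k\lambda_q(\bd))\le F\exp(-\eta ctn^2). \]
The groups with $t(L)=0$ contribute exactly $F$. Hence
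\[ w_q(\bd)\le F+F(n+1)\sum_{t\ge1}\exp\bigl(-\eta ctn^2+Ct\sqrt\mu\bigr)=(1+o(1))F. \]

(b) First consider a separated sequence. The hypothesis gives $q\in\sigma$, and so
$\lambda_q\ge c\mu$. It also gives a fixed $\eta>0$ such that eventually
$\log f(q^{e_q})\le(\frac23-\eta)e_q\lambda_q$. For $k\le e_q-j$ the main part of the
exponent in \eqref{chord} is then at most $m_q-\eta j\lambda_q$. Repeat the summation
which gave \eqref{upper} and use Lemma \ref{lowerM}. The proportion of groups with
$k_q\le e_q-j$ is at most $\exp(O(\mu)-cj\mu)$, uniformly in $j$.

It follows that there is $C=C(\pi,\eps)$ such that, for all large $N$ satisfying the
hypothesis, the proportion with $k_q<e_q-C$ is at most $1/N$. Otherwise there would
be a separated sequence of counterexamples with $C\to\infty$, contrary to the
preceding bound. Finally, $k_q\ge e_q-C$ implies $d(S)\ge e_q-C$, and $k_q\ge1$
implies that $G$ is not nilpotent.
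\end{proof}

\section{The groups of order $p^aq^b$}

We evaluate the formula of Theorem \ref{structure} for two primes with
$p\mid q-1$. This includes $p=2$ with any odd prime $q$. The result is uniform in $b$.

\begin{theorem}\label{two}
Let $p,q$ be fixed primes with $p\mid q-1$. As $a\to\infty$, uniformly for
$1\le b\le a$,
\[ f(p^aq^b)\sim f(p^a)f(q^b)+\frac1{b!}\sum_{d=1}^ag_p(a,d)\,p^{bd}. \]
Almost every group of order $p^aq^b$ is either nilpotent or of the form
$C_q^b\rtimes P$, where $P$ has $p$-class two and acts as the group $C_p^b$ of
diagonal matrices.
\end{theorem}

\begin{proof}
We may pass to subsequences. If $b^2/a\to\infty$, then Theorem \ref{threshold}(a)
applies, and \eqref{gauss} shows that the second term is negligible. So let
$b=O(\sqrt a)$. By \eqref{gauss}, the terms with $|d-2a/3|>\sqrt a$ are negligible in
the sum. By Theorem \ref{structure} for the orders $p^a$ and $p^aq^b$, it suffices
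to show that, uniformly for the other $d$,
\[ h(q^b,d)\sim f(q^b)+p^{bd}/b!. \]

Let $h_k$ count the actions of $C_p^d$ whose image has rank $k$. Note that
$k(C_p^k)=k$, so $k\le b$. We have $h_0=f(q^b)$. For $k=b$ the $q$-group is
elementary abelian, and the action is given by an unordered set of $b$ independent
characters. Thus $h_b\sim p^{bd}/b!$. In general $h_k\le\nu_kp^{kd}$, where $\nu_k$ is
the number of groups $S\rtimes C_p^k$ with $|S|=q^b$ and faithful action. This
settles the case of bounded $b$, so let $b\to\infty$.

For $1\le k\le b-C$, Theorem \ref{local}(b) gives
$h_k\le\max\{f(q^b),p^{bd}\}\exp(-cb^2)$. The sum of these terms is $o(h_0+h_b)$.

Let $k=b-j$ with $1\le j\le C$. The module $U$ in \eqref{count} is a sum of $b$
characters, of which $k$ form a basis of the character group. Up to automorphisms
of $C_p^k$, there are at most $b!\,p^{kj}$ such sequences. Every character occurs at
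most $j+1$ times, and there is no relation $\chi_1\chi_2=\chi_3$ among basis
characters. So the exponent in \eqref{count} is $O(b)$. Hence
$h_k\le b!\exp(O(b))\,p^{(b-1)d}=o(h_b)$, because $b\log b=o(d)$.
\end{proof}

\subsection{The groups of order 2304}

Take $p=2$, $q=3$ and $b=2$. By Theorem \ref{two}, almost all groups of order
$9\cdot2^a$ are central extensions of $S_3\times S_3\times C_2^{d-2}$ by an
elementary abelian $2$-group, where $d$ is close to $2a/3$. For $a=8$ the largest
term of the formula has $d=5$. It corresponds to $S_3\times S_3\times C_2^3$, which
is the group $(288,1040)$ at the head of the list of ancestors in \cite{EH}.
Theorem \ref{two} makes no assertion about an individual order, but the table
shows that it already has the right size here.

\begin{center}
\begin{tabular}{l|r|r}
 & computed in \cite{EH} & formula of Theorem \ref{two}\\ \hline
all groups of order $2304$ & $15\,756\,130$ & $1.13\cdot10^7$\\
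descendants of $(288,1040)$; term $d=5$ & $8\,937\,790$ & $1.07\cdot10^7$
\end{tabular}
\end{center}

\end{document}
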